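\documentclass[a4paper,10pt]{article}
\usepackage{amsmath,amssymb}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\Sq}{\mathrm{Sq}}
\newcommand{\lk}{\mathrm{lk}}
\newcommand{\head}[1]{\par\medskip\noindent{\bf #1}\ }
\newcommand{\qed}{\hfill$\square$\par\medskip}

\begin{document}

\title{Embeddings of closed manifolds in codimension two and\\
Hilbert's tenth problem over the rationals}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\noindent{\bf Abstract}

Let $M$ be a closed smooth $n$-manifold. Can an algorithm decide whether $M$ embeds in $\R^{n+2}$?
Let $n\equiv1$ mod $8$ and $n\geq25$. From a polynomial $F$ with integer coefficients we construct a closed 4-connected $n$-manifold which embeds in $\R^{n+2}$ if and only if $F$ has a rational zero. This holds for smooth embeddings and for arbitrary topological embeddings. By the recently announced unsolvability of Hilbert's tenth problem over $\Q$, there is therefore no such algorithm. This answers a question of Manin and Weinberger in codimension two. The main point is that the Kervaire form can force a linking number outside the middle dimension to be odd.

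We obtain the same result for closed hypersurfaces.

\section{Introduction and Main results}

Let $M$ be a closed oriented $n$-manifold smoothly embedded in $\R^{n+2}$. Then $M$ has a Seifert hypersurface, so it bounds a parallelizable manifold. In low dimensions, conditions of this kind solve the embedding problem. Every closed 3-manifold embeds in $\R^5$ \cite{Wall3}. A closed oriented 4-manifold embeds smoothly in $\R^6$ exactly when it is spin and has signature zero \cite{CS,Rub}.

We ask whether there is a computable criterion in every dimension. Manin and Weinberger \cite[\S1]{MW} left open whether embeddability of closed manifolds in Euclidean space is decidable. We show that in codimension two the problem contains Hilbert's tenth problem over $\Q$. (Theorem 1.1.)

\head{Definition}
A {\it topological embedding} of a compact manifold is a continuous injection. We do not assume local flatness.
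\medskip

All manifolds are smooth. As the input or output of an algorithm, a manifold is given by a $C^1$ triangulation, as in \cite[\S2.2]{MW}.

\head{Theorem 1.1}
{\it Let $n\equiv1$ mod $8$ and $n\geq25$. There is an algorithm which assigns to each polynomial $F\in\Z[t_1,\dots,t_k]$, with $k$ arbitrary, a closed, 4-connected, stably parallelizable $n$-manifold $M_F$ such that the following are equivalent.

(1) $F$ has a zero in $\Q^k$.

(2) $M_F$ embeds smoothly in $\R^{n+2}$.

(3) $M_F$ embeds topologically in $\R^{n+2}$.

\noindent Moreover, every $M_F$ embeds smoothly in $\R^{n+3}$.}
\medskip

Theorem 1.1 of the recent preprint \cite{H10} states that no algorithm decides whether a polynomial with integer coefficients has a rational zero, the number of variables being part of the input. From it we get:

\head{Corollary 1.2}
{\it Fix $n\equiv1$ mod $8$ with $n\geq25$. No algorithm decides whether a closed, 4-connected, stably parallelizable $n$-manifold embeds in $\R^{n+2}$. This holds for smooth, PL and topological embeddings, with or without local flatness.}
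\medskip

Let $N$ be a closed $m$-manifold. We can also ask whether $N$ is a hypersurface of $\R^{m+1}$.

\head{Theorem 1.3}
{\it Let $m\equiv2$ mod $8$ and $m\geq26$. There is an algorithm which assigns to each $F\in\Z[t_1,\dots,t_k]$ a closed, simply connected, stably parallelizable $m$-manifold $N_F$ with the following properties.

(1) If $F$ has a rational zero, then $N_F$ embeds smoothly in $\R^{m+1}$.

(2) If $F$ has no rational zero, then $N_F$ does not embed topologically in $\R^{m+1}$.}

\head{Note.}
Theorems 1.1 and 1.3 do not depend on \cite{H10}. That preprint is used only to pass from these reductions to undecidability.
\medskip

In \cite{MW} Manin and Weinberger proved that smooth embeddability of $m$-manifolds {\it with boundary} in $\R^d$ is undecidable when $d-m$ is positive and even and $11m\geq10d+1$. Their unknown is the Euler class of the normal bundle. This class vanishes for closed oriented submanifolds, and their examples always have PL embeddings. In \cite{MTW} Matou\v sek, Tancer and Wagner proved undecidability for PL embeddings of simplicial complexes in $\R^d$, $d\geq 5$, in codimensions zero and one. Their proof rests on the fundamental group.

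In \cite{CKMVW} quadratic equations are encoded by maps to even-dimensional spheres. In \cite{FWZ} Filakovsk\'y, Wagner and Zhechev proposed to apply this to embeddings of complexes, with linking numbers as the unknowns. We use this idea. Their argument has a gap \cite{Sk}: the complexes which force two spheres to link control only the parity of the linking number \cite{KS}. We also control only a parity, and this is why $\Q$ appears instead of $\Z$. We obtain the parity from the Kervaire form. In the middle dimension, the relation between this form and linking numbers is due to Levine \cite{Lev}. We move it to another dimension by a secondary cohomology operation.

\head{Problem 1.4.}
Does Theorem 1.1 hold for all large $n$? What is the least $n$ for which embeddability of closed $n$-manifolds in $\R^{n+2}$ is undecidable?
\medskip

Here is the plan. In \S2 we recall the Kervaire form and define the Seifert operator of an embedding. In \S3 we find two conditions which this operator must satisfy. In \S4 we build a manifold from a system of quadratic equations and embed it by ambient surgery when the system has a suitable solution. In \S5 we deduce Theorems 1.1 and 1.3.

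\section{Framed cobordism and the Kervaire form}

From now on we fix $j\equiv2$ mod $4$ with $j\geq10$, and we put
$$n=2j+5,\qquad d=n+2,\qquad p=j+3.$$
Thus $n+1=2p$ and $p\equiv1$ mod $4$. Coefficients are in $\Z$ unless indicated. We write $\sigma$ for the generator of $H^1(S^1)$. A framing means a stable framing.

Let $K_p=K(\Z_2,p)$, with fundamental class $\iota$. The reduced stable homotopy group $\pi^s_{2p}(K_p)$ is $\Z_2$. An element of it is nonzero exactly when $\Sq^{p+1}\iota\neq0$ in its mapping cone. A closed framed $2p$-manifold $E$ and a class $y\in H^p(E;\Z_2)$ define an element $q(E,y)$ of this group. The function $q$ is the {\it Kervaire form}. It is a framed cobordism invariant of the pair $(E,y)$, and
\begin{equation}\label{quad}
q(E,y+y')=q(E,y)+q(E,y')+\langle y\cup y',[E]\rangle .
\end{equation}
These facts are due to Browder and Brown \cite{Bro,Brown}.

\head{Proposition 2.1}
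{\it Let $Z$ be a connected finite complex. Let $y\in H^p(Z;\Z_2)$ satisfy $\Sq^1y=0$ and $\Sq^{p-1}y=0$. Let $g:E\to Z$ be a map from a closed framed $2p$-manifold. Then $q(E,g^*y)$ depends only on $y$ and on $g_*[E]\in H_{2p}(Z;\Z_2)$.}
\medskip

Let $\Phi$ be Adem's secondary operation \cite{Adem}, which comes from the relation $\Sq^2\Sq^2=0$ on integral classes. For $u\in H^k(Z)$ with $\Sq^2u=0$, it gives
$$\Phi(u)\in H^{k+3}(Z;\Z_2)/\Sq^2H^{k+1}(Z;\Z_2).$$
It is natural, additive, and commutes with suspension. It is nonzero on the generator of $H^j(S^j\cup_{\eta^2}e^{j+3})$, where $\eta^2$ generates $\pi_2^s=\Z_2$.

Let $M$ be a closed connected oriented $n$-manifold, topologically embedded in $S^d$. Put $A=S^d-M$. Take a retraction $r:U_0\to M$ of an open neighborhood of $M$. Take a map $s:A\to S^1$ which represents a generator of $H^1(A)\cong\Z$. Put
$$g=(r,s):U_0-M\longrightarrow M\times S^1 .$$
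Let $R$ be $\Z$ or $\Z_2$.

\head{Proposition 2.2}
{\it (1) The map $g$ induces an isomorphism
$$H^*(M\times S^1;R)\cong\varinjlim H^*(U-M;R),$$
where $U$ runs over the open neighborhoods of $M$. Hence restriction defines a ring homomorphism $\rho:H^*(A;R)\to H^*(M\times S^1;R)$, which commutes with Steenrod squares.

(2) For $0<k\leq n$, the map $\rho$ is injective in degree $k$, and
$$H^k(M\times S^1;R)=\rho H^k(A;R)\oplus\bigl(H^k(M;R)\times1\bigr).$$

(3) If $N\subset U_0$ is a compact smooth $d$-manifold with $M$ in its interior, then $g|\partial N$ has degree $\pm1$.}
\medskip

For a smooth embedding, Proposition 2.2 describes the boundary of a tubular neighborhood. We prove Propositions 2.1 and 2.2 in the appendix.

\head{Definition}
Let $a\in H^i(M;R)$ with $0\leq i<n$. By Proposition 2.2 (2), there are unique classes $\bar a\in H^{i+1}(A;R)$ and $\lambda(a)\in H^{i+1}(M;R)$ such that
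$$\rho(\bar a)=a\times\sigma+\lambda(a)\times1 .$$
We call the homomorphism $\lambda$ the {\it Seifert operator} of the embedding. The map $a\mapsto\bar a$ is an isomorphism.

\head{Note.}
Suppose that the embedding is smooth and that $H^1(M)=0$. Let $e:M\to A$ be a small push along a nowhere zero normal field. Then $g\circ e$ is homotopic to the inclusion of $M\times\{\mathrm{point}\}$. Hence $\lambda(a)=e^*\bar a$, and $\lambda$ records linking numbers.

\section{A necessary condition for embedding in codimension two}

Let $M$ be a closed connected oriented $n$-manifold. We prove two restrictions on the Seifert operator of any topological embedding of $M$ in $S^d$. The first will give our equations. The second will exclude their trivial solution.

\head{Definition}
We call $M$ {\it admissible} if the following hold.

(1) $M$ is simply connected and stably parallelizable, and $H_*(M)$ is torsion-free.

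(2) $H^{j+1}(M)=0$ and $\Sq^2H^j(M;\Z_2)=0$.
\medskip

Let $M$ be admissible. By (2), $\Phi$ is defined without indeterminacy on all of $H^{j-1}(M)$, $H^j(M)$ and $H^j(M\times S^1)$. For $a\in H^{j-1}(M)$ put
$$\kappa(M,a)=q\bigl(M\times S^1,\ \Phi(a)\times\sigma\bigr)\in\Z_2 .$$
We have $\Sq^1\Phi(a)=0$, because there is no torsion. We have $\Sq^{p-1}\Phi(a)=0$, because $H^{n-1}(M;\Z_2)=0$. So Proposition 2.1 applies to the class $\Phi(a)\times\sigma$. In particular $\kappa(M,a)$ does not depend on the framing of $M\times S^1$.

\head{Proposition 3.1}
{\it If $H^{2j-1}(M)=0$, then $\lambda(a)^2=0$ for all $a\in H^{j-1}(M)$.}

\head{Proposition 3.2}
{\it If $M$ is admissible, then for all $a\in H^{j-1}(M)$,
$$\langle\Phi(a)\cup\Phi(\lambda(a)),[M]\rangle=\kappa(M,a).$$}

We begin with a lemma.

\head{Lemma 3.3}
{\it If $M$ is admissible and $a\in H^{j-1}(M)$, then $\lambda(\Phi(a))=\Phi(\lambda(a))$.}

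\head{Proof.}
Put $u=\lambda(a)$. We have $\rho(\Sq^2\bar a)=\Sq^2a\times\sigma+\Sq^2u\times1=0$. Since $\rho$ is injective, $\Phi(\bar a)$ is defined. Let $\varphi\in H^p(A;\Z_2)$ represent it. Since $\Phi$ is additive and commutes with suspension,
$$\Phi(\rho(\bar a))=\Phi(a)\times\sigma+\Phi(u)\times1 .$$
For a small neighborhood $U$, the classes $\bar a$ and $g^*\rho(\bar a)$ agree on $U-M$. By naturality, $\varphi$ and $g^*\Phi(\rho(\bar a))$ differ there by an element of $\Sq^2H^{j+1}(U-M;\Z_2)$. In the direct limit this subgroup maps into $\Sq^2H^{j+1}(M\times S^1;\Z_2)=0$. Hence
\begin{equation}\label{phi}
\rho(\varphi)=\Phi(a)\times\sigma+\Phi(u)\times1,
\end{equation}
which is the assertion. \qed

\head{Proof of Proposition 3.1.}
The product $a\cup\lambda(a)$ lies in $H^{2j-1}(M)=0$. Hence $\rho(\bar a^2)=\lambda(a)^2\times1$. This class lies in both summands of Proposition 2.2 (2), so it is zero. \qed

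\head{Proof of Proposition 3.2.}
Take $u$ and $\varphi$ as in (\ref{phi}). Take a compact smooth neighborhood $N$ of $M$ so small that, on $\partial N$,
$$\varphi=g^*(\Phi(a)\times\sigma)+r^*\Phi(u).$$
Give $\partial N$ the framing induced from $S^d$. It is a framed boundary from both sides. The class $r^*\Phi(u)$ extends over $N$, and the class $\varphi$ extends over $S^d-\mathrm{Int}\,N$. Therefore $q$ vanishes on both classes. By (\ref{quad}) and Proposition 2.2 (3),
$$q\bigl(\partial N,g^*(\Phi(a)\times\sigma)\bigr)=\langle\Phi(a)\cup\Phi(u),[M]\rangle .$$
By Proposition 2.1, applied to $g|\partial N$ and to the identity of $M\times S^1$, the left side is $\kappa(M,a)$. \qed

\section{A sufficient condition for embedding in codimension two}

We first construct one hypersurface $V_0\subset S^d$ on whose boundary $\kappa$ is nonzero. Then we attach handles to $V_0$ which express given equations.

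\head{Definition}
A compact $(n+1)$-manifold $V$ with nonempty boundary is {\it special} if the following hold.

(1) $V$ is stably parallelizable, and $V$ and $\partial V$ are simply connected.

(2) $H_*(V)$ is free and is zero outside the degrees $0,\ j,\ j+3,\ j+6,\ 2j$.

(3) All intersection pairings $H_k(V)\times H_{n+1-k}(V)\to\Z$ vanish.

\head{Lemma 4.1}
{\it Let $V$ be special and put $M=\partial V$. For $R=\Z$ or $\Z_2$ there are exact sequences
\begin{equation}\label{ses}
0\to H^k(V;R)\to H^k(M;R)\to H_{n-k}(V;R)\to0 .
\end{equation}
The manifold $M$ is admissible and 4-connected. Moreover $H^{2j-1}(M)=0$, and $H^j(V;R)\to H^j(M;R)$ is an isomorphism.}

\head{Proof.}
By (2) and (3), the maps $H^k(V,M;R)\to H^k(V;R)$ vanish. This and duality give (\ref{ses}). The statements about the groups $H^k(M)$ follow by inspection of degrees, since $j\geq10$. Finally, every class of $H^j(M;\Z_2)$ comes from $V$, and $H^{j+2}(V;\Z_2)=0$. Hence $\Sq^2H^j(M;\Z_2)=0$. \qed

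\head{Proposition 4.2}
{\it There is a special manifold $V_0$, smoothly embedded in $S^d$, with the following properties. Put $M_0=\partial V_0$.

(1) $H_k(V_0)\cong\Z$ for $k=j,\,j+3,\,j+6$, and $H_{2j}(V_0)=0$. The operation $\Phi$ is nonzero on a generator of $H^j(V_0)$.

(2) A generator of $H_j(V_0)$ is represented by a sphere $z_0$ embedded in $M_0$.

(3) There is a class $a_0\in H^{j-1}(M_0)$ with $\kappa(M_0,a_0)=1$.}
\medskip

We use Wall's embedding theorem \cite{WallIV}. Let $K$ be a finite connected $k$-complex and $Z$ a closed $m$-manifold, with $k\leq m-3$. Let $f:K\to Z$ be $(2k-m+1)$-connected. Then $f$ is homotopic to a homotopy equivalence onto a compact $m$-dimensional submanifold $N\subset Z$ with $\pi_1(\partial N)\cong\pi_1(N)$. Its use to prescribe the Seifert pairing of a hypersurface goes back to Farber \cite{Far}.

\head{Proof of Proposition 4.2.}
Put $L=S^j\cup_{\eta^2}e^{j+3}$. The group $\pi_{j+5}(L)$ is in the stable range, so there is an exact sequence
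$$0=\pi_5^s\to\pi_{j+5}(L)\to\pi_2^s\to\pi_4^s=0 .$$
Let $\gamma$ be the nonzero element of $\pi_{j+5}(L)\cong\Z_2$. Put $K=L\cup_\gamma e^{j+6}$. Since $\gamma=-\gamma$, there is a self-equivalence $\varepsilon$ of $K$ which is the identity on $L$ and has degree $-1$ on the top cell.

By Wall's theorem there is a compact $d$-manifold $N\subset S^d$ with simply connected boundary, and a homotopy equivalence $i:K\to N$. Put $C=S^d-\mathrm{Int}\,N$. It is simply connected by van Kampen's theorem, and it is a Spanier--Whitehead dual of $K$. Hence $C\simeq S^j\cup e^{j+3}\cup e^{j+6}$. Duality exchanges the two attaching classes between consecutive cells, so both are again $\eta^2$. The sequence above shows that they determine the homotopy type. Thus there is a homotopy equivalence $h:K\to C$.

By the Mayer--Vietoris sequence, $\partial N\to N\times C$ is a homology isomorphism in degrees below $2j$. So it is $(2j-1)$-connected. Since $\dim K\leq2j-1$, the map $(i,h)$ lifts up to homotopy to a map $K\to\partial N$. Both $K$ and $\partial N$ are $(j-1)$-connected, and $2(j+6)-(n+1)+1=7$. So Wall's theorem applies again. We obtain a compact $(n+1)$-manifold $V_0\subset\partial N$ with $V_0\simeq K$ and with simply connected boundary $M_0$. It is stably parallelizable and satisfies (1).

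Let $z$ and $X$ generate $H_j(V_0)$ and $H_{j+6}(V_0)$. Write a superscript $-$ for a cycle pushed into $N$, and $+$ for a cycle pushed into $C$. By Alexander duality, $\lk(X^-,z^+)$ and $\lk(X^+,z^-)$ are $\pm1$. Their difference is the intersection number $X\cdot z$ in $V_0$, up to sign. Replacing $h$ by $h\circ\varepsilon$ keeps the first number and changes the sign of the second. Hence we may suppose $X\cdot z=0$. The pairing on $H_p(V_0)\cong\Z$ vanishes because $p$ is odd. So $V_0$ is special.

The pair $(V_0,M_0)$ is $(j-1)$-connected by duality, so $\pi_j(V_0,M_0)=H_j(V_0,M_0)$. The class $z$ is zero in this group because $X\cdot z=0$. Hence it comes from $\pi_j(M_0)$. General position gives the embedded sphere $z_0$ of (2).

We prove (3). By (\ref{ses}), $H^k(M_0)\cong\Z$ for $k=j-1$ and $k=j+2$, and $H^k(V_0)\to H^k(M_0)$ is an isomorphism for $k=j,\,j+3,\,j+6$. Let $a_0$ generate $H^{j-1}(M_0)$. Let $\lambda$ be the Seifert operator of $M_0\subset S^d$, and let $e$ push $M_0$ outward from $V_0$.

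In $S^d-V_0$ the sphere $e(z_0)$ is homologous to $z^+$. It links $X$ once, so it generates $H_j(S^d-V_0)$. The map $H_j(S^d-V_0)\to H_j(S^d-M_0)$ is Alexander dual to the isomorphism $H^{j+6}(V_0)\to H^{j+6}(M_0)$. The class $\bar a_0$ generates $H^j(S^d-M_0)$. Therefore
$$\langle\lambda(a_0),z_0\rangle=\langle\bar a_0,e(z_0)\rangle=\pm1 .$$
By (1), $\Phi(\lambda(a_0))\neq0$. By Lemma 3.3, $\Phi(a_0)\neq0$. These two classes generate $H^{j+3}(M_0;\Z_2)$ and $H^{j+2}(M_0;\Z_2)$, so their product is nonzero by Poincar\'e duality. Proposition 3.2 gives $\kappa(M_0,a_0)=1$. \qed

We fix $V_0$, $z_0$ and $a_0$ for the rest of the paper.

Let $Q=(Q_1,\dots,Q_l)$ be a system of quadratic forms with integer coefficients in the unknowns $x_0,\dots,x_\nu$. Write
$$Q_c=\sum_{i=1}^{g_c}\ell_{ci}\,\ell'_{ci}\qquad(g_c\geq1),$$
where $\ell_{ci}$ and $\ell'_{ci}$ are linear forms with integer coefficients. We take the following $2j$-manifolds and call them the {\it pieces}.

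(a) For $1\leq k\leq\nu$, a copy of $S^j\times D^j$. Let $z_k$ be its core sphere.

(b) For $1\leq c\leq l$, the connected sum $W_c$ of $g_c$ copies of $S^j\times S^j$. Let $\alpha_{ci},\beta_{ci}$ be the standard spheres in the $i$-th copy.

Let $V_1$ be the boundary connected sum of $V_0$ and the manifolds $P\times D^6$, where $P$ runs over the pieces. Fix $v\in\partial D^6$ and place the spheres of $P$ in $P\times\{v\}$. We form the sum away from all these spheres. Then $z_0,\dots,z_\nu$ and the $\alpha_{ci},\beta_{ci}$ lie in $\partial V_1$ and form a basis of $H_j(V_1)$. Since $\partial V_1$ is simply connected, they define a homomorphism
$$\theta:H_j(V_1)\longrightarrow\pi_j(\partial V_1).$$
We call the following elements of $H_j(V_1)$ the {\it relations}:
$$\alpha_{ci}-\ell_{ci}(z_0,\dots,z_\nu),\qquad \beta_{ci}-\ell'_{ci}(z_0,\dots,z_\nu).$$
Represent their images under $\theta$ by disjoint embedded spheres in $\partial V_1$. This is possible since $2j<n$. The normal bundles are stably trivial of rank $j+5$, hence trivial. Since $j\equiv2$ mod $4$, we have
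\begin{equation}\label{bott}
\pi_j(SO(j+5))=\pi_j(SO)=0 .
\end{equation}
So the framings of these spheres are unique up to homotopy and reflection.

\head{Definition}
$V_Q$ is the result of attaching $(j+1)$-handles to $V_1$ along these spheres.

\head{Proposition 4.3}
{\it (1) If $Q=0$ has an integer solution with $x_0=1$, then $V_Q$ embeds smoothly in $S^d$.

(2) For every $Q$, the manifold $V_Q$ embeds smoothly in $S^{d+1}$.}
\medskip

We deduce it from two lemmas.

\head{Lemma 4.4}
{\it Let $P$ be a piece. Let $\xi\in H^j(P)$ satisfy $\xi^2=0$. Then $P$ embeds smoothly in $S^j\times\R^{j+1}$ so that the generator of $H^j(S^j\times\R^{j+1})$ restricts to $\xi$.}

\head{Proof.}
Let $f:S^j\to S^j$ be a smooth map of degree $k$. The sphere $\{(f(y),y)\mid y\in S^j\}$ in $S^j\times\R^{j+1}$ has a stably trivial normal bundle of rank $j+1$. This bundle is trivial. So $S^j\times\R^{j+1}$ has a self-embedding of degree $k$ on $H^j$, for every $k\in\Z$. Hence it is enough to treat a primitive class $\xi$, up to sign. The case $P=S^j\times D^j$ is then clear.

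Let $P=W_c$. Take the standard $S^j\times S^j\subset S^j\times\R^{j+1}$, and add $g_c-1$ copies of $S^j\times S^j$ inside a small ball by connected sum. This embedding realizes one primitive class of square zero.

Any primitive class of square zero is part of a hyperbolic pair. The orthogonal complement of the pair is even, unimodular and of signature zero, so it is hyperbolic. Hence any two such classes differ by an isometry of the intersection form. For even $j\geq4$, every isometry is induced by a diffeomorphism of $W_c$ \cite[Theorem 2]{Kre}. We compose the embedding with such a diffeomorphism. \qed

\head{Lemma 4.5}
{\it Let $\xi:H_j(V_1)\to\Z$ be a homomorphism with $\xi(z_0)=1$. Suppose that its restriction to each piece, viewed as a cohomology class, has square zero. Then there are a smooth embedding $V_1\subset S^d$ with simply connected complement, and a class $\mu\in\pi_j(S^d-V_1)$, such that
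$$e_*\theta(u)=\xi(u)\,\mu\qquad\text{for all }u\in H_j(V_1).$$
Here $e:\partial V_1\to S^d-V_1$ is the outward push.}

\head{Proof.}
Start with $V_0\subset S^d$. Take an embedded sphere in $S^d-V_0$ which is homotopic to $e(z_0)$ and disjoint from it. Its normal bundle is trivial. Let
$$T=S^j\times D^{j+1}\times D^6$$
be a thin tubular neighborhood of it. Put $\mu=S^j\times\{0\}\times\{w\}$, where $w\in\partial D^6$. Since $2j+1<d$, a generic homotopy from $e(z_0)$ to $\mu$ in $S^d-V_0$ misses the core of $T$. We push it radially out of $\mathrm{Int}\,T$.

Take disjoint round balls $B_P\subset\mathrm{Int}\,D^6$, one for each piece $P$. Embed $P$ in $S^j\times\mathrm{Int}\,D^{j+1}$ by Lemma 4.4. The products $P\times B_P$ are disjoint hypersurfaces in $\mathrm{Int}\,T$. Let $u$ be a basis sphere of $P$. Then $e(u)$ lies in
$$S^j\times D^{j+1}\times\Bigl(D^6-\bigcup_P B_P\Bigr).$$
Its last coordinate is constant, and its first coordinate has degree $\xi(u)$. So it is homotopic in this set to $\xi(u)\mu$.

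Join each $P\times B_P$ to $V_0$ by a thin band along an arc. Generic arcs miss the finitely many homotopies above. We obtain an embedding of $V_1$ for which the formula holds on the basis. The boundary of a regular neighborhood of $V_1$ is the double of $V_1$, which is simply connected. So the complement is simply connected by van Kampen's theorem, and the formula holds for all $u$ by additivity. \qed

\head{Proof of Proposition 4.3.}
(1) Let $x$ be the solution. Define $\xi$ by
$$\xi(z_k)=x_k,\qquad \xi(\alpha_{ci})=\ell_{ci}(x),\qquad \xi(\beta_{ci})=\ell'_{ci}(x).$$
Then $\langle\xi^2,[W_c]\rangle=2Q_c(x)=0$. Embed $V_1$ by Lemma 4.5. Since $\xi$ kills the relations, the attaching spheres become null-homotopic in $S^d-V_1$ when pushed outward. We have $2(j+1)<d$. Hence they bound disjoint embedded $(j+1)$-discs, which leave $V_1$ in the outward direction and do not meet it again.

The normal bundle of each disc has rank $j+6$. The unit normal field of $V_1$ is a section of it over the boundary. This section extends over the disc, because $\pi_j(S^{j+5})=0$. Thicken the disc in the $j+5$ normal directions orthogonal to the section. This attaches an embedded $(j+1)$-handle to the hypersurface $V_1$. By (\ref{bott}), the resulting hypersurface is diffeomorphic to $V_Q$.

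(2) Embed $V_1$ in $S^d$ by Lemma 4.5, with $\xi=0$ on all pieces. Regard $S^d$ as the equator of $S^{d+1}$. After the outward push, the attaching spheres bound disjoint discs in the upper hemisphere. The normal 2-frame of $V_1$ extends over these discs, because the space of 2-frames in $\R^{j+7}$ is $(j+4)$-connected. We thicken the discs as in (1). \qed

\section{The proof of Theorems 1.1 and 1.3}

Put $M_Q=\partial V_Q$. We apply \S3 to $M_Q$ and obtain a partial converse of Proposition 4.3 (1).

\head{Proposition 5.1}
{\it If $M_Q$ embeds topologically in $S^d$, then $Q=0$ has an integer solution with $x_0$ odd.}

\head{Lemma 5.2}
{\it $V_Q$ is special, and there is a class $a\in H^{j-1}(M_Q)$ with $\kappa(M_Q,a)=1$.}

\head{Proof of Lemma 5.2.}
The relations and $z_0,\dots,z_\nu$ together form a basis of $H_j(V_1)$. Hence $H_{j+1}(V_Q)=0$, and $H_j(V_Q)$ is free on $z_0,\dots,z_\nu$. The groups in degrees $j+3$ and $j+6$ are those of $V_0$. The group $H_{2j}(V_Q)$ is free on the $[W_c]$. There is no other reduced homology.

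The spheres $z_1,\dots,z_\nu$ miss $V_0$, and $H_6(V_Q)=0$. So the intersection pairings vanish, as they do in $V_0$. A framing of $V_1$ extends over the handles by (\ref{bott}). The handles change neither the fundamental group of $V_1$ nor that of its boundary. Thus $V_Q$ is special.

Shrink $V_0$ into the interior of $V_Q$, and put $Y=V_Q-\mathrm{Int}\,V_0$. This is a framed cobordism between $M_0$ and $M_Q$. The groups $H_*(Y,M_0)=H_*(V_Q,V_0)$ are free and lie in degrees $j$ and $2j$. In degree $j$ they are generated by the absolute cycles $z_1,\dots,z_\nu$ of $Y$. So the coboundary of $a_0$ in $H^j(Y,M_0)$ is zero, and $a_0$ extends to a class $\tilde a\in H^{j-1}(Y)$. Let $a$ be its restriction to $M_Q$.

The exact sequence of $(Y,M_0)$ gives $H^{j+1}(Y;\Z_2)=0$. Hence $\Phi(\tilde a)$ is defined. Any representative $b$ of it restricts to $\Phi(a_0)$ on $M_0$ and to $\Phi(a)$ on $M_Q$. The framed cobordism $(Y\times S^1,b\times\sigma)$ now gives $\kappa(M_Q,a)=\kappa(M_0,a_0)=1$. \qed

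\head{Proof of Proposition 5.1.}
Let $\lambda$ be the Seifert operator of the embedding. By Lemma 4.1, $\lambda(a)$ is the restriction of a class $\xi\in H^j(V_Q)$. Put $x_k=\langle\xi,z_k\rangle$.

By Proposition 3.1 we have $\lambda(a)^2=0$, so $\xi^2=0$ by (\ref{ses}). The relations are zero in $H_j(V_Q)$. Hence
$$0=\langle\xi^2,[W_c]\rangle=2\sum_i\langle\xi,\alpha_{ci}\rangle\langle\xi,\beta_{ci}\rangle=2Q_c(x).$$

By Proposition 3.2 and Lemma 5.2, $\Phi(\lambda(a))\neq0$. On $H^j(V_Q)$ and $H^j(V_0)$, the operation $\Phi$ is defined without indeterminacy, since the cohomology vanishes in degrees $j+1$ and $j+2$. By naturality $\Phi(\xi)\neq0$. Restriction to $V_0$ is an isomorphism in degree $j+3$, so $\Phi(\xi|V_0)\neq0$. But $\xi|V_0$ is $x_0$ times a generator, and $\Phi$ is additive. Therefore $x_0$ is odd. \qed

It remains to choose $Q$. The next lemma is a variant of R.~M.~Robinson's reduction of rational equations to homogeneous integer equations.

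\head{Lemma 5.3}
{\it From $F\in\Z[t_1,\dots,t_k]$ one can compute a system $Q$ of integral quadratic forms with the following properties.

(1) If $F$ has a rational zero, then $Q=0$ has an integer solution with $x_0=1$.

(2) If $Q=0$ has an integer solution with $x_0\neq0$, then $F$ has a rational zero.}

\head{Proof.}
Take $D\geq1$ with $\deg F\leq D$. Write $F=\sum c_m m$, where $m$ runs over the monomials of degree at most $D$. The unknowns are $x_0$, $w'$, $v_1,\dots,v_4$, and one unknown $w_m$ for each such $m$. Write $w$ for the unknown of the monomial $1$. The equations are
\begin{gather*}
w\,w_{t_im}=w_{t_i}w_m\qquad(1\leq i\leq k,\ \deg m<D),\\
w\sum_m c_mw_m=0,\qquad\quad ww'=x_0^2+v_1^2+v_2^2+v_3^2+v_4^2 .
\end{gather*}

Let $t$ be a rational zero of $F$. Take an integer $w\geq1$ such that all $w_m=w\cdot m(t)$ are integers. Put $x_0=w'=1$, and write $w-1$ as a sum of four squares. This proves (1).

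Take a solution with $x_0\neq0$. The last equation gives $w\neq0$. Put $t_i=w_{t_i}/w$. By induction on the degree, $w_m/w=m(t)$. Hence $F(t)=0$. \qed

\head{Proof of Theorem 1.1.}
Put $j=(n-5)/2$. Take $Q$ from Lemma 5.3 and put $M_F=M_Q$. It is 4-connected and stably parallelizable by Lemmas 4.1 and 5.2. It embeds in $\R^{n+3}$ by Proposition 4.3 (2).

Condition (1) implies (2) by Lemma 5.3 (1) and Proposition 4.3 (1). Clearly (2) implies (3). Condition (3) implies (1) by Proposition 5.1 and Lemma 5.3 (2).

Finally, the construction is effective. The pair $(V_0,z_0)$ depends only on $n$, so it is fixed finite data. The manifold $V_1$ is an explicit boundary connected sum of $V_0$ and standard manifolds. Each attaching sphere can be taken to be a tubed sum of parallel copies of the basis spheres, with multiplicities read from the $\ell_{ci}$ and $\ell'_{ci}$. Our proofs use only the homotopy classes of these spheres. So any choice of tubes and framings will do, and no solution of $Q=0$ is needed to make it. \qed

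\head{Proof of Theorem 1.3.}
Put $n=m-1$ and take $Q$ as above. Let $N_F=\partial(V_Q\times[0,1])$ be the double of $V_Q$. It is simply connected and stably parallelizable.

If $F$ has a rational zero, then $V_Q$ is a two-sided hypersurface in $\R^{m+1}$ by Lemma 5.3 (1) and Proposition 4.3 (1). The boundary of its thickening is $N_F$. Conversely, $M_F$ is a submanifold of $N_F$. So a topological embedding of $N_F$ in $\R^{m+1}$ gives one of $M_F$ in $\R^{n+2}$, and $F$ has a rational zero by Theorem 1.1. \qed

\bigskip
\noindent{\large\bf Appendix. The proof of Propositions 2.1 and 2.2}
\medskip

We start with Proposition 2.1. We use the Adem relation which underlies the Kervaire invariant in dimensions $8k+2$ \cite{BP}. Since $p\equiv1$ mod $4$, it reads
$$\Sq^{p+1}=\Sq^2\Sq^{p-1}+\Sq^p\Sq^1 .$$

A pair $(E,g)$ defines an element of the reduced group $\pi^s_{2p}(Z)$. Let $\delta$ be the difference of two such elements with the same class in $H_{2p}(Z;\Z_2)$. We must show that $y\circ\delta=0$ in $\pi^s_{2p}(K_p)$.

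Let $Z_\delta$ be the stable mapping cone of $\delta$. Its cohomology agrees with that of $Z$ in degrees below $2p$. So $y$ extends to a class $\tilde y$ on $Z_\delta$ with $\Sq^1\tilde y=0$ and $\Sq^{p-1}\tilde y=0$. Hence $\Sq^{p+1}\tilde y=0$.

Suppose $y\circ\delta\neq0$. Then $\Sq^{p+1}\iota$ is nonzero in the cone of $y\circ\delta$. It vanishes on $K_p$, so it is the class of the attached cell. By naturality, $\Sq^{p+1}\tilde y$ is the class of the attached cell of $Z_\delta$. This class is nonzero, because $\delta$ is zero in mod 2 homology. This contradiction proves Proposition 2.1.

\medskip
We turn to Proposition 2.2. Since $M$ is a compact neighborhood retract, duality gives $H^k(S^d,A;R)\cong H_{d-k}(M;R)$. By excision, the first group equals $H^k(U,U-M;R)$ for every $U$. Let $\tau\in H^2(S^d,A)$ correspond to $[M]$. For $y\in H^k(M;R)$, the class $r^*y\cup\tau$ corresponds to $\pm y\cap[M]$. Hence
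$$H^k(M;R)\longrightarrow H^{k+2}(S^d,A;R),\qquad y\longmapsto r^*y\cup\tau,$$
is an isomorphism. This is the Thom isomorphism of a topological submanifold, which does not require local flatness \cite[VIII.11]{Dold}.

The coboundary $H^1(A)\to H^2(S^d,A)$ is an isomorphism. So it takes $s^*\sigma$ to $\pm\tau$, and the coboundary of $g^*(y\times\sigma)$ is $\pm r^*y\cup\tau$. Also $r^*$ identifies $H^*(M;R)$ with $\varinjlim H^*(U;R)$. Therefore the limit of the exact sequences of the pairs $(U,U-M)$ breaks into short exact sequences
$$0\to H^k(M;R)\to\varinjlim H^k(U-M;R)\to H^{k-1}(M;R)\to0 .$$
The first map sends $y$ to $g^*(y\times1)$. The second sends $g^*(y\times\sigma)$ to $\pm y$. This proves (1).

For $0<k<d-1$, the Mayer--Vietoris sequence of $S^d=A\cup U$ gives
$$H^k(A;R)\oplus H^k(U;R)\cong H^k(U-M;R).$$
Passing to the limit gives (2).

Let $\omega$ generate $H^n(M)$. Then
$$\langle g^*(\omega\times\sigma),[\partial N]\rangle=\pm\langle r^*\omega\cup\tau,[N,\partial N]\rangle=\pm\langle\omega,[M]\rangle=\pm1,$$
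which is (3).

{\footnotesize
\begin{thebibliography}{99}

\bibitem{Adem} J. Adem, The iteration of the Steenrod squares in algebraic topology, Proc. Nat. Acad. Sci. U.S.A. 38 (1952), 720--726.

\bibitem{Bro} W. Browder, The Kervaire invariant of framed manifolds and its generalization, Ann. of Math. 90 (1969), 157--186.

\bibitem{Brown} E. H. Brown, Jr., Generalizations of the Kervaire invariant, Ann. of Math. 95 (1972), 368--383.

\bibitem{BP} E. H. Brown, Jr. and F. P. Peterson, The Kervaire invariant of $(8k+2)$-manifolds, Bull. Amer. Math. Soc. 71 (1965), 190--193.

\bibitem{CKMVW} M. \v Cadek, M. Kr\v c\'al, J. Matou\v sek, L. Vok\v r\'inek and U. Wagner, Extendability of continuous maps is undecidable, Discrete Comput. Geom. 51 (2014), 24--66.

\bibitem{CS} S. E. Cappell and J. L. Shaneson, Imbeddings and immersions of four-dimensional manifolds in $\R^6$, in: Geometric Topology, Academic Press, 1979, 301--303.

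\bibitem{Dold} A. Dold, Lectures on Algebraic Topology, Springer, 1972.

\bibitem{Far} M. Farber, Isotopy types of knots of codimension two, Trans. Amer. Math. Soc. 261 (1980), 185--209.

\bibitem{FWZ} M. Filakovsk\'y, U. Wagner and S. Zhechev, Embeddability of simplicial complexes is undecidable, Proc. ACM-SIAM Symposium on Discrete Algorithms, 2020.

\bibitem{KS} R. Karasev and A. Skopenkov, Some `converses' to intrinsic linking theorems, arXiv:2008.02523.

\bibitem{Kre} M. Kreck, Isotopy classes of diffeomorphisms of $(k-1)$-connected almost-parallelizable $2k$-manifolds, Lecture Notes in Math. 763, Springer, 1979, 643--663.

\bibitem{Lev} J. Levine, Polynomial invariants of knots of codimension two, Ann. of Math. 84 (1966), 537--554.

\bibitem{MW} F. Manin and S. Weinberger, Algorithmic aspects of immersibility and embeddability, arXiv:1812.09413.

\bibitem{MTW} J. Matou\v sek, M. Tancer and U. Wagner, Hardness of embedding simplicial complexes in $\R^d$, J. Eur. Math. Soc. 13 (2011), 259--295.

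\bibitem{H10} OpenAI, Hilbert's tenth problem over the rational numbers, preprint, September 2026, github.com/openai/math.

\bibitem{Rub} D. Ruberman, Imbedding four-manifolds and slicing links, Math. Proc. Cambridge Philos. Soc. 91 (1982), 107--110.

\bibitem{Sk} A. Skopenkov, Extendability of simplicial maps is undecidable, arXiv:2008.00492.

\bibitem{Wall3} C. T. C. Wall, All 3-manifolds imbed in 5-space, Bull. Amer. Math. Soc. 71 (1965), 564--567.

\bibitem{WallIV} C. T. C. Wall, Classification problems in differential topology IV. Thickenings, Topology 5 (1966), 73--94.

\end{thebibliography}
}

\end{document}
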